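\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\id{\operatorname{id}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\cM{\mathcal{M}}

\title[Lipschitz stability]{Lipschitz stability of manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For closed Riemannian manifolds with sectional curvature and volume bounded below and diameter bounded above, Grove, Petersen, Wu and Perelman showed that only finitely many homeomorphism types occur. We show that, in every dimension, the homeomorphisms can be chosen bi-Lipschitz with a uniform constant. This answers a question of Lott. If such manifolds converge to an Alexandrov space, then they are eventually uniformly bi-Lipschitz homeomorphic to it. This is the case of Riemannian manifolds in the Lipschitz stability theorem announced by Perelman.
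\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cheeger's finiteness theorem \cite{C1970}, in its later form \cite{GW1988}, has a topological half and a metric half. Closed $n$-manifolds with $|\sec|\le 1$, diameter at most $D$ and volume at least $v$ have finitely many diffeomorphism types, and their metrics are uniformly bi-Lipschitz equivalent to finitely many fixed ones. When the upper curvature bound is dropped, the topological half survives. There are finitely many homotopy types \cite{GP1988} and homeomorphism types \cite{GPW1990}, \cite{P1991}; for diffeomorphism types see \cite{GPW1990}, \cite{PW2020}. To our knowledge, the metric half has been obtained only in special situations: for surfaces \cite{BL2003}, \cite{BB2005}, near a limit whose tangent cones are almost Euclidean \cite{Y1991}, \cite{BGP1992}, and with Lipschitz homotopy equivalences in place of homeomorphisms \cite{MY2019}. Perelman announced that his stability theorem holds with bi-Lipschitz homeomorphisms, but no proof has appeared; see \cite{K2007}, \cite{L2018}.

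This paper supplies the metric half. Let $\cM(n,D,v)$ be the class of closed connected Riemannian $n$-manifolds with
\[
\sec\ge -1,\qquad \operatorname{diam}\le D,\qquad \vol\ge v>0 .
\]
A map $f$ is \textbf{$L$-bi-Lipschitz} if $L^{-1}d(x,x')\le d(f(x),f(x'))\le L\,d(x,x')$ for all $x,x'$. Lott \cite[\S 3]{L2004} asked whether $\cM(n,D,v)$ is covered by finitely many balls for the Lipschitz distance. The answer is yes.

\begin{theorem}\label{thm:finite}
Given $n$, $D$ and $v$, there are a constant $L$ and finitely many manifolds in $\cM(n,D,v)$ such that every member of $\cM(n,D,v)$ admits an $L$-bi-Lipschitz homeomorphism onto one of them.
\end{theorem}

\begin{theorem}\label{thm:stable}
Suppose that $M_i\in\cM(n,D,v)$ converges in the Gromov--Hausdorff sense to $X$, with approximating maps $\iota_i\colon X\to M_i$. Then there are a constant $L$ and, for all large $i$, $L$-bi-Lipschitz homeomorphisms $h_i\colon X\to M_i$ with $\sup_X d(h_i,\iota_i)\to 0$.
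\end{theorem}

Both follow from a local statement, which plays the role that Cheeger's injectivity radius estimate has under two-sided bounds.

\begin{theorem}\label{thm:chart}
Given $n$ and $v>0$, there is a constant $L$ with the following property. If $M$ is a complete Riemannian $n$-manifold with $\sec\ge-1$ and $\vol B(p,1)\ge v$, then $B(p,1/L)$ admits an $L$-bi-Lipschitz embedding into $\R^n$.
\end{theorem}

Dimension four is included, although homeomorphic smooth $4$-manifolds need not be bi-Lipschitz homeomorphic \cite{DS1989}. The next corollary gives a metric form of a theorem of Kapovitch \cite{K2002}, who proved that the spaces of directions in it are homeomorphic to spheres.

\begin{corollary}\label{cor:limit}
A space $X$ as in Theorem~\ref{thm:stable} is a Lipschitz manifold. For each $p\in X$, the space of directions $\Sigma_p$ is bi-Lipschitz homeomorphic to the round sphere, and a neighborhood of $p$ is bi-Lipschitz homeomorphic to a ball about the vertex of the tangent cone, with $p$ sent to the vertex.
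\end{corollary}

\begin{corollary}\label{cor:open}
A complete $n$-manifold with $\sec\ge0$ and $\vol B(p,r)\ge vr^n$ for all $r>0$ is $L$-bi-Lipschitz homeomorphic to $\R^n$, where $L$ depends only on $n$ and $v$.
\end{corollary}

Any quantity that depends only on the quasi-isometry class of the metric can now be read off from a fixed model. For instance, the manifolds of Corollary~\ref{cor:open} have the same Hodge cohomology as $\R^n$, namely none. Theorem~\ref{thm:finite} is also the hypothesis of \cite[Proposition~1]{L2004}, which bounds the positive eigenvalues of the Hodge Laplacian; this was Lott's reason for asking the question, see also \cite{AT2025}.

The plan of the proof has a parallel in the work of Gell-Redman and Rochon \cite{GR2015} on the Hodge cohomology of foliated boundary metrics. Their main step takes place in the regular neighborhoods $\mathbb B^k\times C(\Sigma)$ of a stratified space. The link has smaller depth and is known by induction, the neighborhood is compared with a resolution on which the question can be answered directly, and the local answers are patched together. Only the quasi-isometry class of the metric enters. We use a similar scheme, but none of their theorems, with the quasi-isometry class itself as the unknown. A regular neighborhood corresponds to a ball that is close to a cone. Depth corresponds to an ordering of cones. The resolution is a convex disc in the smooth manifold rather than a finite cover, and here we follow Perelman \cite{P1994} and Kapovitch \cite{K2002}. Partitions of unity correspond to Sullivan's deformation theorem \cite{S1979}, applied to a Whitney cover one color at a time as in Tukia and V\"ais\"al\"a \cite{TV1982}. The stopping scale in Section~\ref{sec:charts} is in the spirit of quantitative stratification, see \cite{LN2020}.

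We do not prove Perelman's announced theorem for arbitrary Alexandrov spaces, since Section~\ref{sec:links} uses a smooth gradient flow on $M_i$. Our constants come from compactness arguments and are not explicit.

\section{Limit spaces and cones}\label{sec:cones}

Manifolds are connected and have no boundary. We use freely the basic theory of Alexandrov spaces \cite{BGP1992}, \cite{BBI2001}. In particular, a sequence of complete pointed $n$-manifolds with $\sec\ge-1$ has a convergent subsequence. The limit is an Alexandrov space of dimension at most $n$, with equality exactly when the volumes of the unit balls about the base points stay bounded below.

We write $Z/s$ for the space $Z$ with distances divided by $s$. The \textbf{distortion} of a map $f$ is $\sup|d(f(x),f(x'))-d(x,x')|$. A convergence $(Z_i,z_i)\to(Z,z)$ is always realized by maps $\iota_i$ into $Z_i$. These are defined on larger and larger balls about $z$, send $z$ to $z_i$, have distortion tending to zero, and have images that become dense in every ball of fixed radius about $z_i$. We write $x_i\to x$ if $d(x_i,\iota_i(x))\to0$.

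For a pointed Riemannian $n$-manifold, set
\[
\Lambda(M,p)=\inf\{L\ge1 : B(p,1/L)\text{ admits an $L$-bi-Lipschitz embedding into }\R^n\}.
\]
This number is finite, and
\begin{equation}\label{eq:scale}
s\,\Lambda(M,p)\le\Lambda(M/s,p)\le\Lambda(M,p)\qquad\text{for }0<s\le1 .
\end{equation}

Let $K=C(\Sigma)$ be a nonnegatively curved cone with vertex $o$. We identify $\Sigma$ with the unit sphere of $K$ and write $d_\Sigma$ for its angle metric. We put $|w|=d(o,w)$ and denote dilations by $w\mapsto tw$. For $\xi\in\Sigma$, let
\[
b_\xi(t\xi')=t\cos d_\Sigma(\xi,\xi').
\]
The function $\xi\mapsto b_\xi(w)$ has maximum $|w|$, attained only at $w/|w|$ if $w\ne o$. Hence $w\mapsto b_{\bullet}(w)$ is a continuous, injective and proper map from $K$ to the continuous functions on $\Sigma$.

By the splitting theorem, $K=\R^k\times K_0$, where $K_0$ is a cone containing no line. Translation by $u\in\R^k$ is written $w\mapsto w+u$, and
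\begin{equation}\label{eq:additive}
b_\xi(w+u)=b_\xi(w)+b_\xi(u).
\end{equation}
We will need the fact that
\begin{equation}\label{eq:spine}
(K,u)\text{ isometric to }(K,o)\quad\Longrightarrow\quad u\in\R^k .
\end{equation}
Indeed, if $u\ne o$ is a second vertex, then the segment from $u$ to $o$ extends beyond $o$. So $u/|u|$ has an antipode in $\Sigma$, and $u$ lies on a line through $o$.

\begin{definition}
For pointed proper metric spaces, we write $(Z,z)\preceq(Z',z')$ if there is a map $e\colon Z\to Z'$, not necessarily continuous, such that for all $x,x'\in Z$,
\[
d(e(x),e(x'))\ge d(x,x'),\qquad d(z',e(x))=d(z,x).
\]
\end{definition}

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item[(i)] The relation $\preceq$ is transitive and is preserved under limits. If $(Z,z)\preceq(Z',z')\preceq(Z,z)$, then both maps are bijective isometries.
\item[(ii)] Let $M_i$ be complete with $\sec\ge-\kappa_i$. Let $r_i\le s_i$ and $\kappa_is_i^2\to0$. If $(M_i/s_i,y_i)\to(Z,z)$ and $(M_i/r_i,y_i)\to(Z',z')$, then $(Z,z)\preceq(Z',z')$. Likewise $(Z,z)\preceq(T_zZ,o)$ for any nonnegatively curved $Z$.
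\end{enumerate}
\end{lemma}

\begin{proof}
Transitivity is clear. If a sequence of maps satisfies the two conditions up to errors that tend to zero on bounded sets, then its pointwise limit along a nonprincipal ultrafilter satisfies them exactly. If $e\colon Z\to Z'$ and $e'\colon Z'\to Z$ are as in the definition, then $e'e$ is a noncontracting self-map of each closed ball about $z$. It is therefore a bijective isometry \cite[\S1.6]{BBI2001}. Since $e$ and $e'$ are noncontracting, each of them is a bijective isometry.

For (ii), send $x$ to the point at the fraction $r_i/s_i$ of a minimal geodesic from $y_i$ to $x$, use the monotonicity of comparison angles, and pass to the limit. For the tangent cone, send $x$ to the initial vector of such a geodesic, taken with length $d(z,x)$.
\end{proof}

A \textbf{conical sequence} is a sequence of complete pointed $n$-manifolds $(M_i,p_i)$ with $\sec\ge-\kappa_i$ and $\kappa_i\to0$, which converges to an $n$-dimensional cone $(K,o)$. Given one, choose $R_i\to\infty$ so slowly that $\kappa_iR_i^2\to0$ and $\iota_i$ is defined on $B(o,2R_i)$. For $\xi\in\Sigma$ and $x,y\in M_i$, put
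\[
a_\xi=\iota_i(R_i\xi),\qquad \beta_\xi(y,x)=d(a_\xi,y)-d(a_\xi,x).
\]
The law of cosines gives two facts, uniformly in $\xi$ and $\xi'$. First, $\beta_\xi(p_i,x_i)\to b_\xi(w)$ whenever $x_i\to w$. Second, if $d(p_i,y_i)$ is bounded, then the comparison angles in curvature $-\kappa_i$ satisfy
\begin{equation}\label{eq:angle}
\widetilde\angle(a_\xi,y_i,a_{\xi'})\longrightarrow d_\Sigma(\xi,\xi').
\end{equation}
The next lemma says that the same functions $\beta_\xi$ serve as coordinates at every smaller scale at which the manifold still looks like $K$.

\begin{lemma}\label{lem:coord}
Let $(M_i,p_i)\to(K,o)$ be a conical sequence, let $y_i\in B(p_i,1)$ and let $0<s_i\le6$.
\begin{enumerate}
\item[(i)] Every subsequential limit $(Z,z)$ of $(M_i/s_i,y_i)$ satisfies $(K,o)\preceq(Z,z)$.
\item[(ii)] Suppose that $(M_i/r_i,y_i)\to(K,o)$ for some $r_i\le s_i$. Then $(M_i/s_i,y_i)\to(K,o)$. This convergence can be realized so that, whenever $x_i\to w$,
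\[
s_i^{-1}\beta_\xi(y_i,x_i)\longrightarrow b_\xi(w)\qquad\text{uniformly in }\xi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a minimal geodesic from $y_i$ to each $a_\xi$, and let $e_i(t\xi)$ be its point at distance $ts_i$ from $y_i$. By \eqref{eq:angle} and the monotonicity of comparison angles,
\begin{equation}\label{eq:noncontract}
s_i^{-1}d(e_i(w),e_i(w'))\ge d(w,w')-o(1)
\end{equation}
uniformly on bounded sets. An ultralimit $e\colon K\to Z$ of the $e_i$ proves (i).

In case (ii), Lemma~\ref{lem:order} gives $(Z,z)\preceq(K,o)$, so $e$ is a bijective isometry. Let $w_i\to w$, and write the ultralimit of $e_i(w_i)$ as $e(w')$. Applying \eqref{eq:noncontract} to $w_i$ and $w'$ gives $w'=w$. Thus $e_i$ tends to $e$ uniformly on bounded sets along the ultrafilter. The subsequence and the ultrafilter were arbitrary, so the $e_i$ realize a convergence to $(K,o)$.

Since $\beta_\xi$ is $1$-Lipschitz in $x$, we may take $x_i=e_i(w)$ with $w=t\xi'$. Monotonicity gives $\widetilde\angle(a_\xi,y_i,x_i)\ge d_\Sigma(\xi,\xi')-o(1)$, and hence $s_i^{-1}\beta_\xi(y_i,x_i)\le b_\xi(w)+o(1)$. For fixed $T$, the triangle inequality gives
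\[
s_i^{-1}\beta_\xi(y_i,x_i)\ge T-s_i^{-1}d(e_i(T\xi),x_i)=T-d(T\xi,w)-o(1).
\]
As $T\to\infty$, the quantity $T-d(T\xi,w)$ tends to $b_\xi(w)$ uniformly in $\xi$.
\end{proof}

\section{From local maps to global maps}\label{sec:glue}

An \textbf{$L$-immersion} is a map that is $L$-bi-Lipschitz on some neighborhood of each point. Between topological $n$-manifolds, it is a local homeomorphism by invariance of domain. We will use the following observation several times. If $f$ is continuous on a compact ball $\overline B(x,r)$ and open on $B(x,r)$, then
\begin{equation}\label{eq:frontier}
\text{the frontier of }f(B(x,r))\text{ lies in }f(\{d(x,\cdot)=r\}).
\end{equation}
Part (ii) of the next lemma goes back to John \cite{J1968}.

\begin{lemma}\label{lem:inj}
\begin{enumerate}
\item[(i)] Let $h$ be a local homeomorphism from the $r$-neighborhood of a set $E\subset\R^n$ to $\R^n$, with $|h-\id|\le r/10$. Then $h$ is injective on $E$.
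\item[(ii)] Let $M$ be a complete $n$-manifold and $f\colon B(p,R)\to\R^n$ an $L$-immersion. Then $f$ is $L$-bi-Lipschitz on $B(p,R/(2L^2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x\in E$. The restriction of $h$ to $B(x,r)$ is proper over $B(x,r/2)$, so it is a trivial covering there. The connected set $B(x,2r/5)$ lies in one sheet, and $h$ is injective on it. Two points with the same image are at most $r/5$ apart.

(ii) A segment of length less than $R/L$ starting at $f(p)$ has a lift starting at $p$, because any partial lift has length less than $R$. These lifts define a continuous right inverse $g$ of $f$ on $B(f(p),R/L)$. It is locally $L$-Lipschitz, hence $L$-Lipschitz. The map $f$ is $L$-Lipschitz on $B(p,R/2)$. The subset of $B(p,R/(2L^2))$ on which $gf=\id$ is open, closed and nonempty.
\end{proof}

The one deep external result that we need is Sullivan's deformation theorem \cite{S1979}, in the quantitative form of Tukia and V\"ais\"al\"a \cite[\S3]{TV1981}; see also \cite{Lu1988}. It holds in every dimension.

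\begin{theorem}[\cite{S1979}, \cite{TV1981}]\label{thm:sullivan}
Let $U\subset\R^n$ be open, let $A\subset U$ be compact and let $\eps>0$. There is $\delta>0$, and for each $L$ there is $L'$, with the following property. If $h\colon U\to\R^n$ is an injective $L$-immersion with $|h-\id|\le\delta$, then $h$ agrees on $A$ with an $L'$-bi-Lipschitz homeomorphism $\widetilde h$ of $\R^n$ satisfying $|\widetilde h-\id|\le\eps$.
\end{theorem}

It is essential for us that $\delta$ does not depend on $L$. In \cite{TV1981} the deformation is defined on a $C^0$ neighborhood of the inclusion in the space of all embeddings, and the Lipschitz constant of the result is estimated afterwards.

We use the theorem in a uniform version. Let $A$ be any set of diameter at most $R$, and let $h$ be an $L$-immersion, not assumed injective, on the $1$-neighborhood of $A$. \emph{Then the same conclusion holds with $\delta=\delta(n,R,\eps)$ and $L'=L'(n,R,\eps,L)$.} To see this, let $A'$ be the union of those closed cubes of diameter $1/4$ in a fixed grid that meet $A$. Let $U$ be the $1/4$-neighborhood of $A'$. If $\delta\le1/20$, then $h$ is injective on $U$ by Lemma~\ref{lem:inj}(i). Up to translation, only finitely many pairs $(U,A')$ occur.

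For a ball $B=B(x,r)$, we write $tB=B(x,tr)$.

\begin{proposition}\label{prop:glue}
Given $n$, $C\ge1$ and $\eps>0$, there is $\delta>0$, and for each $L$ there is $L'$, with the following property. Let $B_a=B(x_a,r_a)$ be finitely many balls in a proper metric space, with each $3B_a$ a topological $n$-manifold. Let $f_a\colon3B_a\to N$ be injective $L$-immersions into a metric space $N$. Assume that:
\begin{enumerate}
\item[(a)] each $3B_a$ meets at most $C$ of the other balls $3B_b$, and $r_a\le Cr_b$ when they meet;
\item[(b)] $d(f_a,f_b)\le\delta r_a$ on $3B_a\cap3B_b$;
\item[(c)] $d(f_a(x),f_a(x'))\ge d(x,x')-\delta r_a$ on $3B_a$;
\item[(d)] the $r_a/C$-neighborhood of $f_a(3B_a)$ has diameter at most $Cr_a$ and admits a $C$-bi-Lipschitz embedding $\chi_a$ into $\R^n$.
\end{enumerate}
Then there is an $L'$-immersion $f\colon\bigcup B_a\to N$ with $d(f,f_a)\le\eps r_a$ on each $B_a$.
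\end{proposition}

\begin{proof}
Color the balls with $J=\lfloor C\rfloor+1$ colors so that the $3B_a$ of any one color are disjoint. Put
\[
\tau=\frac1{2CJ},\qquad\eta=\frac{\tau}{2C},\qquad g_a=\chi_a\circ f_a .
\]
If $\delta\le\tau/2$, then (c) and \eqref{eq:frontier} give
\begin{equation}\label{eq:margin}
B(g_a(x),\eta r_a)\subset g_a(B(x,\tau r_a))\qquad\text{for }x\in\overline{2B_a}.
\end{equation}

We first fix the errors, going downwards from $\eps_J=\eps$. Given $\eps_{m+1}$, choose $\eps_m'<\eta$ with $2C^2\eps_m'\le\eps_{m+1}$. Then choose $\eps_m\le\min(\eps_{m+1},1/(2C))$ with
\[
C\eps_m/\eta\le\delta(n,C^2/\eta,\eps_m'/\eta),
\]
where the right side comes from the uniform version of Theorem~\ref{thm:sullivan}. Finally, put $\delta=\min(\tau/2,\eps_0/(2C))$. None of these choices involves $L$.

Let $t_m=2-m/J$, and let $U_m$ be the union of the balls $t_mB_b$ of color at most $m$. We construct $L_m$-immersions $F_m\colon U_m\to N$ such that
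\begin{equation}\label{eq:inductive}
d(F_m,f_c)\le\eps_mr_c\quad\text{on }U_m\cap3B_c\text{, for every }c .
\end{equation}
Here $L_m$ depends only on $n$, $C$, $\eps$ and $L$. The set $U_0$ is empty, and $f=F_J$ will be the required map.

Suppose that $F_m$ is given. Let $U'$ be the union of the balls $t_{m+1}B_b$ of color at most $m$. For a ball $B_a$ of color $m+1$, let $A$ be the closure of $U'\cap2B_a$. By (a), the $\tau r_a$-neighborhood of $A$ lies in $U_m\cap3B_a$. By \eqref{eq:margin}, \eqref{eq:inductive} and (d), the map
\[
h=\chi_a\circ F_m\circ g_a^{-1}
\]
is defined on the $\eta r_a$-neighborhood of $g_a(A)$. It is a $C^2LL_m$-immersion, and $|h-\id|\le C\eps_mr_a$.

Apply the uniform version of Theorem~\ref{thm:sullivan} with $\eta r_a$ as the unit of length. We obtain a homeomorphism $\widetilde h$ of $\R^n$, with controlled bi-Lipschitz constant, such that $\widetilde h=h$ on $g_a(A)$ and $|\widetilde h-\id|\le\eps_m'r_a$. If $A$ is empty, we take $\widetilde h=\id$. Define
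\[
F_{m+1}=F_m\ \text{ on }U',\qquad F_{m+1}=\chi_a^{-1}\circ\widetilde h\circ g_a\ \text{ on }t_{m+1}B_a .
\]
The second expression makes sense by \eqref{eq:margin}, and the two agree on the overlap. Balls of color $m+1$ are disjoint, so we can do this for all of them at once. On $t_{m+1}B_a\cap3B_c$ we have
\[
d(F_{m+1},f_c)\le(C\eps_m'+\delta)r_a\le\eps_{m+1}r_c ,
\]
which completes the induction.
\end{proof}

As a first application, uniform charts imply stability.

\begin{proposition}\label{prop:local}
Let complete pointed $n$-manifolds $(M_i,p_i)$ converge to $(X,p)$. Suppose that $\Lambda(M_i,x)$ is bounded independently of $i$ and of $x\in B(p_i,2R)$. Let $0<\eps<R/3$. Then, along a subsequence, there are a constant $L$ and injective $L$-immersions $h_i\colon B(p,R)\to M_i$ with $d(h_i,\iota_i)\le\eps$. They are open maps, and their images contain $B(p_i,R-2\eps)$.
\end{proposition}

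\begin{proof}
Let $L_0\ge2$ be larger than the bound on $\Lambda$, and let $x\in\overline B(p,3R/2)$. Choose $L_0$-bi-Lipschitz maps $\chi_i\colon B(\iota_i(x),1/L_0)\to\R^n$ sending the center to $0$. By \eqref{eq:frontier}, their images contain $B(0,L_0^{-2})$. Along a subsequence they converge to an $L_0$-bi-Lipschitz map $\chi\colon B(x,1/L_0)\to\R^n$, whose image also contains that ball. Thus $B(x,L_0^{-3})$ is an $n$-manifold. On it, $\chi_i^{-1}\chi$ is $L_0^2$-bi-Lipschitz, and its distance from $\iota_i$ tends to zero.

Cover $\overline B(p,3R/2)$ by finitely many balls $B_a$ of radius $L_0^{-3}/4$ centered in it, and let the $f_a$ be the corresponding maps $\chi_i^{-1}\chi$. For large $i$, the hypotheses of Proposition~\ref{prop:glue} hold with a fixed $C$ and with $\delta$ as small as we like. We obtain $L$-immersions $h_i$ on a neighborhood of $\overline B(p,3R/2)$ with $d(h_i,\iota_i)\le\eps$, where $L$ is independent of $i$.

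It is enough to treat small $\eps$. The maps $\chi_ih_i\chi^{-1}$ are within $L_0\eps+o(1)$ of the identity. By Lemma~\ref{lem:inj}(i), $h_i$ is therefore injective on a ball about each point of $B(p,R)$, of a radius independent of $\eps$ and $i$. Two points with the same image are at most $3\eps$ apart, so $h_i$ is injective on $B(p,R)$. The last assertion follows from \eqref{eq:frontier}, since $B(p_i,R-2\eps)$ is connected and contains $h_i(p)$.
\end{proof}

\section{From links to regular neighborhoods}\label{sec:links}

In this section $n\ge2$, and $(M_i,p_i)\to(K,o)$ is a conical sequence with $K=C(\Sigma)$. We show that a ball about $p_i$ is bi-Lipschitz equivalent to a region in $K$, with no control on the constant. The convex functions below are a variant of those in \cite{P1994} and \cite{K2002}, and their level sets are used as in \cite{K2002}.

\begin{lemma}\label{lem:convex}
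For large $i$ there are smooth functions $u_i$ on $B(p_i,8)$, with positive definite Hessian, such that $\eta_i:=\sup|u_i-d(p_i,\cdot)|\to0$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and a maximal $\eta$-separated set $\Xi\subset\Sigma$. As $\Sigma$ has dimension $n-1$, we have $|\Xi|\ge c\eta^{1-n}$ with $c>0$ independent of $\eta$. Put $\tau=\eta/(400|\Xi|)$. On $B(p_i,9)$, write $\beta_\xi=\beta_\xi(p_i,\cdot)$ and consider
\[
u=\max_{\xi\in\Xi}\beta_\xi+\tau\sum_{\xi\in\Xi}(\beta_\xi+10)^2 .
\]
Since $\beta_\xi\to b_\xi$, we have $|u-d(p_i,\cdot)|\le3\eta$ for large $i$.

Let $x\in B(p_i,9)$, and let $V_\xi$ be the initial unit vector of a minimal geodesic from $x$ to $a_\xi$. By \eqref{eq:angle} and Toponogov's theorem, the $V_\xi$ are $\eta/2$-separated for large $i$. For a unit vector $V$, the band $|\langle\cdot,V\rangle|<\eta$ in $S^{n-1}$ contains at most $C(n)\eta^{2-n}$ such points. Hence, if $\eta$ is small, $|\langle V_\xi,V\rangle|\ge\eta$ for some $\xi\in\Xi$.

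By Hessian comparison, $\beta_\xi$ has a smooth lower barrier at $x$ with gradient $V_\xi$ and with Hessian at least $-o(1)$, uniformly in $x$. So $u$ has a lower barrier at $x$ with Hessian at least $2\tau\eta^2-o(1)$. Thus $u$ is strictly convex for large $i$. By the smoothing theorem of Greene and Wu \cite{GW1976}, it is a uniform limit on $B(p_i,8)$ of smooth functions with positive definite Hessian. Now let $\eta$ tend to zero slowly.
\end{proof}

\begin{proposition}\label{prop:regular}
Assume that Theorem~\ref{thm:stable} holds in dimension $n-1$. Then $\Sigma$ is bi-Lipschitz homeomorphic to $S^{n-1}$, and so $K$ is bi-Lipschitz homeomorphic to $\R^n$. Moreover, for each $\eps>0$ and infinitely many $i$, there is a bi-Lipschitz embedding $g_i\colon B(p_i,2)\to K$ with $d(\iota_i\circ g_i,\id)\le\eps$.
\end{proposition}

\begin{proof}
Fix $t_0=\min(\eps/3,1/2)$. For $t\in[t_0,3]$ and large $i$, the set $D_i^t=\{u_i\le t\}$ is compact and convex. On it, $u_i$ has a single critical point, a nondegenerate minimum in the interior. Hence $D_i^t$ is diffeomorphic to a closed ball. Let $S_i=\partial D_i^1$.

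Convexity of $u_i$ along the geodesic from $p_i$ to $x$, and along the geodesic of length one leaving $x$ in the direction of the gradient, gives
\[
1-\frac{2\eta_i}{d(p_i,x)}\le|\nabla u_i|(x)\le1+2\eta_i\qquad\text{for }0<d(p_i,x)\le4 .
\]
For $t\in[t_0,3]$, let $\phi_t\colon S_i\to\partial D_i^t$ be the diffeomorphism given by the flow of $\nabla u_i/|\nabla u_i|^2$. The flow lines have speed tending to one. A limit of flow lines is a $1$-Lipschitz curve $c$ in $K$ with $|c(t)|=t$, and such a curve is radial. Therefore
\begin{equation}\label{eq:radial}
x_i\in S_i,\ x_i\to\xi\quad\Longrightarrow\quad\phi_t(x_i)\to t\xi\quad\text{uniformly in }t .
\end{equation}
Moreover, $S_i$ converges to $\Sigma$ as a subset.

Next we estimate the intrinsic distance $d_i$ of $S_i$. If $Y$ is tangent to the level sets and invariant under the flow, then
\[
\frac{d}{dt}|Y|^2=\frac{2\Hess u_i(Y,Y)}{|\nabla u_i|^2}\ge0 .
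\]
So the projection of $\{1\le u_i\le3\}$ onto $S_i$ along flow lines does not increase lengths. Let $x_i,x_i'\in S_i$ tend to $\xi,\xi'$. Join $2\xi$ to $2\xi'$ in the sphere of radius $2$ by a path of length $2d_\Sigma(\xi,\xi')$. By \eqref{eq:radial}, we can approximate it by broken geodesics from $\phi_2(x_i)$ to $\phi_2(x_i')$, of length at most $2d_\Sigma(\xi,\xi')+o(1)$. Projecting these to $S_i$ gives the upper bound in
\[
\tfrac2\pi d_\Sigma(\xi,\xi')-o(1)\le d_i(x_i,x_i')\le2d_\Sigma(\xi,\xi')+o(1).
\]
The lower bound holds because $d_i$ is at least the ambient distance.

By the Arzel\`a--Ascoli theorem, a subsequence of $(S_i,d_i)$ converges to $(\Sigma,d')$, where $d'$ is bi-Lipschitz equivalent to $d_\Sigma$, and this convergence is compatible with that of $M_i$. The limit has dimension $n-1$, so the volumes of the $S_i$ are bounded below. By the Gauss equation, $S_i$ has $\sec\ge-1$ for large $i$; for $n=2$ there is nothing to check. Theorem~\ref{thm:stable} in dimension $n-1$ now gives bi-Lipschitz homeomorphisms $\sigma_i\colon\Sigma\to S_i$ with $d(\sigma_i,\iota_i)\to0$. Since $S_i$ is diffeomorphic to $S^{n-1}$, the first assertion follows.

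Define $G_i(t\xi)=\phi_t(\sigma_i(\xi))$ for $t\in[t_0,3]$. Extend $G_i$ to $t\le t_0$ by identifying $D_i^{t_0}$ with a Euclidean ball and taking the cone on the boundary map. The result is a homeomorphism $\overline B(o,3)\to D_i^3$ between geodesic spaces. It is bi-Lipschitz on each of two closed pieces, hence bi-Lipschitz. By \eqref{eq:radial}, $d(G_i,\iota_i)\le2t_0+o(1)$. We take for $g_i$ the restriction of $G_i^{-1}$.
\end{proof}

\section{From regular neighborhoods to uniform charts}\label{sec:charts}

This section is devoted to the inductive step.

\begin{proposition}\label{prop:step}
Let $n\ge2$. If Theorem~\ref{thm:stable} holds in dimension $n-1$, then Theorem~\ref{thm:chart} holds in dimension $n$.
\end{proposition}

Call a pointed space \textbf{bad} if it is the limit of complete pointed $n$-manifolds $(M_i,p_i)$ with $\sec\ge-1$ and $\Lambda(M_i,p_i)\to\infty$. By a diagonal argument, the bad spaces form a compact set. By \eqref{eq:scale}, this set is invariant under $Z\mapsto Z/s$ for $s\le1$. So the tangent cone of a bad space at its base point is bad.

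Suppose that Theorem~\ref{thm:chart} fails in dimension $n$. Then there is a bad space of dimension $n$, and hence a bad cone $K_1$ of dimension $n$. The bad cones $K$ with $K_1\preceq K$, based at their vertices, form a compact set. All of them have dimension $n$, since a noncontracting map does not decrease Hausdorff dimension. By Lemma~\ref{lem:order}(i), the relation $\preceq$ is a closed partial order on this set, so every chain has an upper bound. We fix a \emph{maximal} element $K=C(\Sigma)=\R^k\times K_0$.

Take $(M_i,p_i)\to(K,o)$ with
\begin{equation}\label{eq:contra}
\Lambda(M_i,p_i)\to\infty .
\end{equation}
After enlarging the $M_i$ by factors that tend to infinity slowly enough, this is a conical sequence and \eqref{eq:contra} still holds. By Proposition~\ref{prop:regular}, $K$ is bi-Lipschitz homeomorphic to $\R^n$. We will contradict \eqref{eq:contra} by constructing immersions $B(p_i,1/4)\to K$ with a constant independent of $i$.

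Fix a metric that induces the pointed Gromov--Hausdorff topology, and let $\alpha>0$. A pair $(y,r)$, with $y\in B(p_i,1)$ and $0<r\le1$, is \textbf{$\alpha$-conical} if $(M_i/r,y)$ is within $\alpha$ of $(K,o)$. For large $i$, the pair $(p_i,1)$ is $\alpha$-conical. Choose $t_i\in(0,1]$ so that each ball $B(x,t_i)$ with $x\in B(p_i,1)$ admits a $2$-bi-Lipschitz embedding into $\R^n$. Define the \textbf{stopping scale}
\[
\rho(x)=t_i+\inf\{r+d(x,y):(y,r)\text{ is $\alpha$-conical}\}.
\]
This function is $1$-Lipschitz, and $t_i\le\rho\le3$ on $B(p_i,1)$. We will see that there are uniform charts below the scale $\rho$, while at that scale the manifold is still close to $K$.

\begin{lemma}\label{lem:A}
For each $\alpha>0$ there is $\Lambda_0$ such that $\Lambda(M_i/\rho(x),x)\le\Lambda_0$ for all large $i$ and all $x\in B(p_i,1)$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are points $x_i$ and scales $s_i=\rho(x_i)$ such that $\Lambda(M_i/s_i,x_i)\to\infty$ and $(M_i/s_i,x_i)$ converges to some $(Z,z)$. This limit is bad and nonnegatively curved. Lemmas~\ref{lem:coord}(i) and~\ref{lem:order}(ii) give
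\[
(K,o)\preceq(Z,z)\preceq(T_zZ,o).
\]
The cone $T_zZ$ is bad, so it is isometric to $K$ by maximality. By Lemma~\ref{lem:order}(i), $(Z,z)$ is isometric to $(K,o)$. Since $K$ is scale invariant, $(x_i,s_i/3)$ is $\alpha$-conical for large $i$. Thus $s_i\le t_i+s_i/3$. The choice of $t_i$ then gives $\Lambda(M_i/s_i,x_i)\le2$, a contradiction.
\end{proof}

We now define approximate coordinates with values in $K$. For $y,x\in M_i$, let $\psi_y(x)$ be a point $w\in K$ that minimizes
\[
\sup_{\xi\in\Sigma}|\beta_\xi(y,x)-b_\xi(w)| .
\]
Note that $\psi_y(y)=o$. The map $w\mapsto b_\bullet(w)$ is continuous, injective, proper and homogeneous. Hence the minimum exists, and for any scales $s_i$,
\begin{equation}\label{eq:psi}
s_i^{-1}\beta_\xi(y_i,x_i)\to b_\xi(w)\text{ uniformly in }\xi\quad\Longrightarrow\quad s_i^{-1}\psi_{y_i}(x_i)\to w .
\end{equation}
Let $\xi_1,\dots,\xi_k\in\Sigma$ be the standard basis of $\R^k$, and put
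\[
F(y)=\big(\beta_{\xi_1}(p_i,y),\dots,\beta_{\xi_k}(p_i,y)\big)\in\R^k .
\]
For each $x\in B(p_i,1/2)$, choose an $\alpha$-conical pair $(y,r)$ with $r+d(x,y)\le\rho(x)$. This is possible because $t_i>0$. Set
\[
\Psi_x=\psi_y+F(y)\colon M_i\to K .
\]

\begin{lemma}\label{lem:B}
For each $\eps>0$ there is $\alpha>0$ such that the following hold for all large $i$ and all $x\in B(p_i,1/2)$, with $s=\rho(x)$.
\begin{enumerate}
\item[(i)] The distortion of $\Psi_x$ on $B(x,s)$ is at most $\eps s$.
\item[(ii)] If $x'\in B(p_i,1/2)$ and $d(x,x')\le s/2$, then $d(\Psi_x,\Psi_{x'})\le\eps s$ on $B(x,s)$.
\item[(iii)] There is a bi-Lipschitz embedding $g\colon B(x,s)\to K$ with $d(g,\Psi_x)\le\eps s$.
\end{enumerate}
\end{lemma}

\begin{proof}
If not, then along a subsequence one of the three statements fails at points $x_i$, for parameters $\alpha_i\to0$. Let $(y_i,r_i)$ be the chosen pairs and let $s_i=\rho(x_i)$. Then $r_i\le s_i\le3$ and $B(x_i,s_i)\subset B(y_i,2s_i)$. By Lemma~\ref{lem:coord}(ii) and \eqref{eq:psi}, we have a convergence $(M_i/s_i,y_i)\to(K,o)$ in which
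\begin{equation}\label{eq:inverse}
z_i\to w\quad\Longrightarrow\quad s_i^{-1}\psi_{y_i}(z_i)\to w .
\end{equation}
So (i) holds for large $i$. The sequence $(M_i/s_i,y_i)$ is conical, so Proposition~\ref{prop:regular} and \eqref{eq:inverse} give (iii) for infinitely many $i$.

For (ii), let $(y_i',r_i')$ be the pair chosen for $x_i'$. Then $r_i'\le2s_i$ and $d(y_i,y_i')\le3s_i$. Pass to a subsequence along which $y_i'\to u\in K$. By Lemma~\ref{lem:coord}(ii), applied to $y_i'$ at the scale $2s_i$, the pointed space $(K,u)$ is isometric to $(K,o)$. Hence $u\in\R^k$ by \eqref{eq:spine}.

Now let $z_i\to w$. From $\beta_\xi(y_i',z_i)=\beta_\xi(y_i,z_i)-\beta_\xi(y_i,y_i')$ and \eqref{eq:additive}, we get
\[
s_i^{-1}\beta_\xi(y_i',z_i)\to b_\xi(w-u),\qquad\text{and so}\qquad s_i^{-1}\psi_{y_i'}(z_i)\to w-u .
\]
On the other hand,
\[
s_i^{-1}\big(F(y_i')-F(y_i)\big)=s_i^{-1}\big(\beta_{\xi_l}(y_i,y_i')\big)_{l=1}^k\longrightarrow u .
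\]
Together with \eqref{eq:inverse}, these give $s_i^{-1}d(\Psi_{x_i}(z_i),\Psi_{x_i'}(z_i))\to0$. Every sequence $z_i\in B(x_i,s_i)$ has a convergent subsequence, so (ii) holds for large $i$. This is a contradiction.
\end{proof}

The embedding in (iii) is close to $\Psi_x$ but has an uncontrolled constant. The charts of Lemma~\ref{lem:A} have a controlled constant but are unrelated to $\Psi_x$. Compactness lets us combine the two properties.

\begin{lemma}\label{lem:C}
Let $0<\eps\le1/200$, and let $\alpha$ be given by Lemma~\ref{lem:B}. There is $L$ such that, for all large $i$ and all $x\in B(p_i,1/2)$, there is an injective $L$-immersion
\[
f_x\colon B(x,\rho(x)/25)\to K\qquad\text{with}\qquad d(f_x,\Psi_x)\le12\eps\rho(x).
\]
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are points $x_i$ for which no such map exists with constant $L_i$, where $L_i\to\infty$. Let $s_i=\rho(x_i)$, and let $(y_i,r_i)$ be the chosen pairs. We work in $N_i=M_i/s_i$. After a translation and a dilation of $K$, the map $\Psi_{x_i}$ becomes $\Phi_i=s_i^{-1}\psi_{y_i}$. On the unit ball about $x_i$, which contains $y_i$, the map $\Phi_i$ has distortion at most $\eps$ and takes values in $B(o,3)$.

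We may assume that $(N_i,x_i)\to(Z,z)$. In $M_i$, the ball $B(x_i,s_i/10)$ lies in $B(p_i,1)$, and $0.9s_i\le\rho\le1.1s_i$ on it. By Lemma~\ref{lem:A} and \eqref{eq:scale}, Proposition~\ref{prop:local} applies with $R=1/20$. Along a subsequence, it gives injective open immersions
\[
h_i\colon B(z,1/20)\to N_i
\]
with a constant independent of $i$. They have distortion at most $3\eps$, and their images contain $B(x_i,1/25)$.

The maps $\Phi_ih_i$ are uniformly bounded and have distortion at most $4\eps$. Pass to a subsequence in which any two of them differ by at most $\eps$ on a fixed finite $\eps$-net of $B(z,1/20)$. Any two of them then differ by at most $11\eps$ everywhere.

Fix one index $j$ of this subsequence. By Lemma~\ref{lem:B}(iii), there is a bi-Lipschitz embedding $g$ of the unit ball of $(N_j,x_j)$ into $K$ with $d(g,\Phi_j)\le\eps$. The map
\[
g\circ h_j\circ h_i^{-1}\colon B(x_i,1/25)\to K
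\]
is an injective immersion within $12\eps$ of $\Phi_i$. Its constant does not depend on $i$, because $j$ is fixed. This contradicts $L_i\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\eps\le1/200$ be a number to be fixed below. Let $\alpha$ and $L$ be given by Lemmas~\ref{lem:B} and~\ref{lem:C}, and let $i$ be large. Choose a maximal set of points $x_a\in\overline B(p_i,1/4)$ such that the balls $B(x_a,\rho_a/300)$ are disjoint, where $\rho_a=\rho(x_a)$. This set is finite because $\rho\ge t_i$. Put
\[
r_a=\rho_a/100,\qquad B_a=B(x_a,r_a),\qquad f_a=f_{x_a}|_{3B_a}.
\]
Since $\rho$ is $1$-Lipschitz, the $B_a$ cover $B(p_i,1/4)$. If $3B_a$ meets $3B_b$, then $d(x_a,x_b)\le\rho_a/10$ and $\rho_a/2\le\rho_b\le2\rho_a$. By the Bishop--Gromov inequality, the number of such $b$ is bounded in terms of $n$.

By Lemmas~\ref{lem:B} and~\ref{lem:C}, the distortion of $f_a$ is at most $25\eps\rho_a$, and
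\[
d(f_a,f_b)\le12\eps\rho_a+\eps\rho_a+12\eps\rho_b\le3700\,\eps r_a\qquad\text{on }3B_a\cap3B_b .
\]
Recall also that $K$ is bi-Lipschitz homeomorphic to $\R^n$. Thus hypotheses (a)--(d) of Proposition~\ref{prop:glue} hold with $N=K$, with $3700\eps$ in place of $\delta$, and with a constant $C$ that depends only on $n$ and $K$.

Let $\delta$ be the number that Proposition~\ref{prop:glue} associates to $n$, this $C$ and the error $1$. It does not depend on $L$, so we may fix $\eps\le\min(\delta/3700,1/200)$ first, and only then $\alpha$ and $L$. For all large $i$ we obtain an $L'$-immersion $B(p_i,1/4)\to K$, with $L'$ independent of $i$. Compose it with a bi-Lipschitz homeomorphism $K\to\R^n$. Lemma~\ref{lem:inj}(ii) then shows that $\Lambda(M_i,p_i)$ is bounded, which contradicts \eqref{eq:contra}.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

We prove Theorems~\ref{thm:stable} and~\ref{thm:chart} together, by induction on $n$. Theorem~\ref{thm:chart} is obvious for $n=1$, where the curvature condition is void. By Proposition~\ref{prop:step}, it remains to show that Theorem~\ref{thm:chart} implies Theorem~\ref{thm:stable} in the same dimension.

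By the Bishop--Gromov inequality, unit balls in members of $\cM(n,D,v)$ have volume bounded below. So Theorem~\ref{thm:chart} bounds $\Lambda(M_i,x)$ uniformly. Apply Proposition~\ref{prop:local} with $R>2D$ and $\eps$ small. The maps $h_i\colon X\to M_i$ are then homeomorphisms. They are $L$-bi-Lipschitz, since both spaces are length spaces. This argument applies to every subsequence. Hence there are $L_1$ and, for all large $i$, $L_1$-bi-Lipschitz homeomorphisms $h_i'\colon X\to M_i$.

Every subsequence has a further subsequence along which $h_i'$ converges to an $L_1$-bi-Lipschitz homeomorphism $h$ of $X$. Along it, $h_i'h^{-1}$ is $L_1^2$-bi-Lipschitz and $d(h_i'h^{-1},\iota_i)\to0$. So the distance from $\iota_i$ to the set of $L_1^2$-bi-Lipschitz homeomorphisms tends to zero. This proves Theorem~\ref{thm:stable} and closes the induction.

If Theorem~\ref{thm:finite} were false, we could choose $M_i\in\cM(n,D,v)$ inductively so that $M_i$ is not $i$-bi-Lipschitz homeomorphic to any $M_j$ with $j<i$. A subsequence converges by Gromov's compactness theorem, and this contradicts Theorem~\ref{thm:stable}.

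For Corollary~\ref{cor:limit}, we may assume $n\ge2$. The space $X$ is a Lipschitz manifold by Theorem~\ref{thm:stable}. The cone $T_pX$ is the limit of a conical sequence. By Proposition~\ref{prop:regular}, $\Sigma_p$ is bi-Lipschitz homeomorphic to $S^{n-1}$. Taking the cone on this map and composing with a chart centered at $p$ gives the last assertion.

For Corollary~\ref{cor:open}, apply Theorem~\ref{thm:chart} to $M/s$ for every $s>0$. Each ball about $p$ then admits an $L$-bi-Lipschitz embedding into $\R^n$ that sends $p$ to $0$. A limit of these is an $L$-bi-Lipschitz embedding of $M$. Its image is open by invariance of domain and closed by completeness, so it is all of $\R^n$.

\section{Some examples}

We end with three examples that mark the limits of the results.

\begin{example}
The constant in Theorem~\ref{thm:stable} cannot be made to tend to $1$. Let $X$ be the surface of a regular tetrahedron, and let $M_i$ be smooth convex surfaces converging to it. A small ball of radius $r$ about a vertex $p$ has area $\pi r^2/2$. If $h\colon X\to M_i$ is an $L$-bi-Lipschitz homeomorphism, then the image of this ball contains $B(h(p),r/L)$. Comparing areas as $r\to0$ gives $\pi/L^2\le L^2\pi/2$, that is, $L\ge2^{1/4}$.
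\end{example}

\begin{example}
Corollary~\ref{cor:limit} does not follow from $X$ being a topological manifold. Let the binary icosahedral group $\Gamma$ act on the second factor of $\R^2\oplus\R^4$, and let $X=S^5/\Gamma$. This orbifold has curvature at least $1$. Along its singular circle, it has regular neighborhoods $\mathbb B^1\times C(S^3/\Gamma)$. It is homeomorphic to $S^5$ by the double suspension theorem, but it is not a Lipschitz manifold \cite{SS1979}. So it is not a noncollapsed limit of manifolds with curvature bounded below, in agreement with \cite{K2002}.
\end{example}

\begin{example}
The sectional curvature bound cannot be replaced by a Ricci curvature bound. Perelman \cite{P1997} constructed closed $4$-manifolds with positive Ricci curvature, bounded diameter, volume bounded below and arbitrarily large second Betti number. Already the topological content of Theorem~\ref{thm:finite} fails for them.
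\end{example}

\end{document}
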